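\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}

\title{Random generators expand modulo all square-free integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two random generators of a Chevalley group give expander Cayley graphs modulo all square-free integers simultaneously. Equivalently, almost every pair that generates a dense subgroup of the product of the groups $G(\F_p)$, in the sense of independent uniform generating pairs, has a spectral gap.
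\end{abstract}

\section{Introduction}

This paper solves the spectral gap problem for random generators of the compact group $\prod_pG(\F_p)$. It is a profinite counterpart of the problem of Gamburd, Jakobson and Sarnak \cite{gjs} on random elements of $SU(2)$.

Let $G$ be a simply connected simple Chevalley group, for instance $SL_n$, and put $G_q=G(\Z/q\Z)$. To a tuple $t=(t_1,\dots,t_k)$ in a group we attach the probability measure
$$\mu_t=\frac12\delta_1+\frac1{4k}\sum_{i=1}^k(\delta_{t_i}+\delta_{t_i^{-1}}).$$
For a tuple in $G_q$, we write $1-\gap(t,q)$ for the norm of convolution by $\mu_t$ on the functions of mean zero on $G_q$. Our main result is as follows.

\begin{theorem}[Expansion Theorem]\label{maini}
There exists $p_0=p_0(G)$ such that the following holds for every $k\geq2$.\\
For each prime $p\geq p_0$, independently, let $s_p$ be uniformly distributed among the $k$-tuples that generate $G_p$, and let $s=(s_p)$. Then, almost surely,
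$$\inf_q\ \gap(s,q)>0,$$
where $q>1$ runs over all square-free integers whose prime factors are at least $p_0$.
\end{theorem}

For a single prime, random generators were shown to expand by Bourgain and Gamburd \cite{bg} in $SL_2$, and by Breuillard, Green, Guralnick and Tao \cite{bggt} in all simple groups of Lie type of bounded rank. Products with a bounded number of factors are treated in \cite{bggt} and by Salehi Golsefidy and Srinivas \cite{sgs}. Becker and Breuillard \cite{bb}, extending work of Breuillard and Gamburd \cite{brg}, recently proved that \emph{all} generating sets expand outside a small family of primes. Powers of one simple group are studied by Lubotzky and Shomroni \cite{lsh}. For arbitrary square-free moduli, expansion is known when the generators are reductions of fixed rational matrices, by Bourgain, Gamburd and Sarnak \cite{bgs}, Varj\'u \cite{varju}, and Salehi Golsefidy and Varj\'u \cite{sgv}. Those proofs use the bounded height of the matrices, which has no analogue for random generators. To our knowledge, the random case with unboundedly many prime factors was open even for $SL_2$, for any fixed $k$.

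Our approach resembles de Saxc\'e's proof of the product theorem in simple Lie groups \cite{saxce}, which itself builds on \cite{emo,lp,bgt,ps}. There, at scale $\delta$, an escape lemma provides a transverse intersection that lowers the dimension by one and costs only $\delta^{-O(\epsilon)}$ in complexity. After boundedly many steps, a set of $\delta^{-O(\epsilon)}$ points is left. We run a similar descent with $q$ in the role of $\delta^{-1}$, first on stabilizers and then on the variety of $k$-tuples. The result is fed into the square-free product theorem of \cite{varju,sgv}.

The second descent needs primes larger than a power of $\log q$. The remaining primes are the real difficulty. If $q$ is the product of the primes up to $L$, one must control words of length about $L$, and these are polynomials whose degree is as large as the fields. We get around this with a walk in which one generator occurs rarely, so that its words have small degree along a bending deformation.

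\bigskip

Two consequences of the theorem are proved at the end of the paper. For \emph{every} $q$ as above, most generating $k$-tuples of $G_q$ have a gap bounded below independently of $q$, and so give Cayley graphs of diameter $O(\log q)$. Also, for a Haar-random tuple in $\prod_{p\geq p_0} G_p$, almost surely all the connected Cayley graphs modulo square-free integers form a family of expanders.

\paragraph{}

Section~\ref{small} shows that a spectral gap follows from the expansion of small sets. Section~\ref{proof} shows that random generators expand small sets, and concludes.

\paragraph{}

We fix an embedding of $G$ in some $SL_N$ and let $d=\dim G$. The following conventions are used throughout.
\begin{itemize}
\item[-] The letters $C$ and $c$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on $G$ and $k$, as do the constants implied in $O(\cdot)$.
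\item[-] A \emph{modulus} is a square-free integer $q>1$ whose prime factors are at least $p_0$. It has $\omega(q)$ prime factors, and $C^{\omega(q)}=q^{o(1)}$.
\item[-] An irreducible representation of $G_q=\prod_{p|q}G_p$ is \emph{primitive} if it is non-trivial on each factor.
\end{itemize}

\section{Small sets and subgroups}\label{small}

We choose $p_0$ so that the following standard facts hold for $p\geq p_0$. Here $\g$ is the Lie algebra of $G$ over $\Fb_p$.
\begin{itemize}
\item[(A)] The group $G_p$ is quasi-simple, its centre has order $O(1)$, and $p^d/2\leq|G_p|\leq p^d$. Its simple quotient has $O(p^d)$ automorphisms, and distinct primes give non-isomorphic quotients. By Goursat's lemma, a subgroup of $G_q$ that projects onto every factor is therefore equal to $G_q$. Non-trivial irreducible complex representations of $G_p$ have dimension at least $p^{1/2}$ \cite{ls}.
\item[(B)] The group $G_p$ acts irreducibly on $\g$, with kernel its centre. There is a constant $C_0$, at least the order of the centre, such that every proper subgroup of $G_p$ has order at most $C_0$ or preserves a non-zero proper subspace of $\g$ \cite{nori,lp}.
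\item[(C)] (B\'ezout's inequality.) In an affine space of bounded dimension, the common zero set of polynomials of degree $O(n)$, $n\geq2$, has at most $n^C$ irreducible components. If $V$ is irreducible over $\Fb_p$, of dimension $r$ and bounded degree, a polynomial of degree $n$ that does not vanish on $V$ has $O(np^{r-1})$ zeros with coordinates in $\F_p$ on $V$.
\end{itemize}

\subsection{Escape for almost invariant measures}

Let the group generated by a tuple $t$ act on a finite set $X$. A unit vector $f\in\ell^2(X)$ is called \emph{$\epsilon$-invariant} if $\|t_if-f\|\leq\epsilon$ for all $i$. The operator $T$ given by $\mu_t$ satisfies $0\leq T\leq1$ and
\begin{equation}\label{dirichlet}
\langle(1-T)f,f\rangle=\frac1{4k}\sum_i\|t_if-f\|^2.
\end{equation}
From an $\epsilon$-invariant vector $f$ one obtains others, as follows.
\begin{itemize}
\item[-] Its push-forward under an equivariant map, whose value at a point is the norm of $f$ on the fibre, is $\epsilon$-invariant. So is its normalized lift from a coset space to the group.
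\item[-] The vector $f^{\otimes r}$ on $X^r$ is $r\epsilon$-invariant.
\item[-] If an invariant subset has mass at least $\gamma$ for $|f|^2$, then it contains an orbit on which the normalized restriction of $f$ is $\epsilon\sqrt{k/\gamma}$-invariant. This follows by summing $\sum_i\|t_if-f\|^2$ over the orbits.
\end{itemize}
Moreover, each $t_i$ changes the $|f|^2$-measure of any set by at most $\epsilon$.

\begin{definition}
A tuple $t$ \emph{$\kappa$-expands small sets modulo $q$} if no $\kappa$-invariant unit vector of $\ell^2(G_q)$ is supported on at most $q^\kappa$ points.
\end{definition}

The first lemma is a version for measures of the escape argument of \cite{emo} and \cite[Section~2.1]{saxce}.

\begin{lemma}[Escape from linear sections]\label{escape}
Let the group generated by $t$ act linearly on a space $U$ of dimension $n$, and let $X$ be a finite orbit in $\mathbb{P}(U)$. Let $f\in\ell^2(X)$ be a $2^{-n-1}$-invariant unit vector. Then every linear section $Y=X\cap\mathbb{P}(U')$ other than $X$ has $|f|^2$-measure at most $1-2^{-n-1}$.
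\end{lemma}
\begin{proof}
Put $\epsilon=2^{-n-1}$ and let $\theta$ be the measure of $X\setminus Y$. If $Y$ is non-empty, then $t_iY\neq Y$ for some $i$, because $X$ is a single orbit. The linear section $Y\cap t_iY$ is strictly contained in $Y$, so it spans a space of smaller dimension. Its complement has measure at most $2\theta+\epsilon$. After at most $n$ such steps we reach the empty set. Hence $1\leq2^n(\theta+\epsilon)$.
\end{proof}

We use it to shrink stabilizers, one dimension at a time.

\begin{lemma}\label{stabilizer}
There exists $c_1>0$ such that the following holds, with $r=d^2$.\\
Let $t$ generate $G_p$, let $H$ be a proper subgroup, and let $f\in\ell^2(G_p/H)$ be a $c_1$-invariant unit vector. Then, with probability at least $c_1$, the common stabilizer of $r$ independent points with law $|f|^2$ has order at most $C_0$.
\end{lemma}
\begin{proof}
This is clear if $|H|\leq C_0$. Otherwise, by (B), $H$ preserves a non-zero proper subspace of $\g$, of dimension $j$ say. We may push $f$ forward to the orbit $X$ of this subspace. By irreducibility $X$ is not a point, so only central elements act trivially on it.

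Represent $W\in X$ by the line through $\xi\otimes\xi$, where $\xi\in\bigwedge^j\g$ is its Pl\"ucker vector. The condition $gW=W$ reads $g\xi\wedge\xi=0$, which is linear in $\xi\otimes\xi$. By Lemma~\ref{escape}, a given non-central element moves a random point with probability at least $c$.

Draw the points one after the other, and let $K$ be the common stabilizer of those drawn so far. If $K$ is not central, fix a non-central $g\in K$. With probability at least $c$, the next point $W$ is moved by $g$. The linear span of the new stabilizer in $\End\g$ then consists of maps that preserve $W$, so it does not contain $\Ad g$, and its dimension has dropped. Thus, with probability at least $c^r$, the stabilizer is central after $r$ draws.
\end{proof}

\subsection{From small sets to the spectral gap}

Expansion of small sets is a statement about the trivial subgroup only. A tensor power trick extends it to all subgroups.

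\begin{proposition}\label{subgroups}
Given $\kappa>0$, there exists $\kappa'>0$ such that, for every $Q$, the following holds for all moduli $q\geq Q'(\kappa,Q)$.\\
Suppose that $t$ generates $G_q$ and $\kappa$-expands small sets modulo every divisor of $q$ that is at least $Q$. Let $H=\prod_{p|q}H_p$, where each $H_p$ is a proper subgroup of $G_p$. Then, for all $g\in G_q$ and $n\geq\log q$,
$$\mu_t^{*n}(gH)\leq q^{-\kappa'}.$$
\end{proposition}
\begin{proof}
Let $n_0=\lfloor\alpha\log q\rfloor$, where $\alpha\in(0,1)$ is so small that $(2k+1)^{rn_0}\leq q^{c_1\kappa/4}$. We claim that $\mu_t^{*2n_0}(H)\leq e^{-\beta n_0}$ for some $\beta=\beta(\kappa)>0$. This suffices, because
$$\mu_t^{*n}(gH)\leq\max_{g'}\mu_t^{*n_0}(g'H)\leq\mu_t^{*2n_0}(H)^{1/2}.$$

Suppose the claim fails. Let $X=G_q/H$, and let $B$ be the ball of radius $n_0$ about the base point in its Schreier graph. Loops of length $2n_0$ at the base point stay in $B$, so the compression of $T$ to $\ell^2(B)$ has norm at least $e^{-\beta/2}$. By (\ref{dirichlet}), there is a $\sqrt{2k\beta}$-invariant unit vector $f$ supported on $B$.

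For $\xi\in X^r$, let $q(\xi)$ be the product of the primes $p|q$ at which the stabilizer of $\xi$ in $G_p$ has order at most $C_0$. This function is constant on the orbits of $G_q$. If $\beta$ is small, Lemma~\ref{stabilizer} applies to the push-forward of $f$ to each $G_p/H_p$. So, under $|f^{\otimes r}|^2$, the mean of $\log q(\xi)$ is at least $c_1\log q$. Hence $q(\xi)\geq q^{c_1/2}$ with probability at least $c_1/2$.

Restricting $f^{\otimes r}$, we get an $O(\sqrt\beta)$-invariant unit vector on an orbit $G_q/\prod K_p$ for which $q_1=q(\xi)$ is at least $q^{c_1/2}$. Push it forward to $G_{q_1}/\prod_{p|q_1}K_p$ and lift it to $G_{q_1}$. For $q$ large, the resulting vector is supported on at most
$$(2k+1)^{rn_0}C_0^{\omega(q_1)}\leq q_1^{\kappa}$$
points, and $q_1\geq Q$. For $\beta$ small it is $\kappa$-invariant, which is a contradiction.
\end{proof}

We now quote the product theorem for square-free moduli \cite[Proposition~14]{varju}, \cite[Proposition~26]{sgv}, and a form of the Balog--Szemer\'edi--Gowers lemma \cite[Lemma~15]{varju}.

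\begin{theorem}\label{product}
Given $\gamma>0$, there exist $\delta,c>0$ such that the following holds for every modulus $q$. If $A\subset G_q$ is symmetric, $|A|<|G_q|^{1-\gamma}$, and
$$\frac{|A\cap gH|}{|A|}<[G_q:H]^{-\gamma}|G_q|^\delta$$
for every $g$ and every proper subgroup $H$, then $|AAA|\geq c|A|^{1+\delta}$.
\end{theorem}

\begin{lemma}\label{bsg}
Let $\nu$ be a symmetric probability measure on a finite group and let $K>2$. If $\|\nu*\nu\|_2>K^{-1}\|\nu\|_2$, there is a symmetric set $A$ such that
$$|A|\leq K^{O(1)}\|\nu\|_2^{-2},\qquad|AAA|\leq K^{O(1)}|A|,\qquad\min_{g\in A}\nu*\nu(g)\geq\frac{K^{-O(1)}}{|A|}.$$
\end{lemma}

The argument of Bourgain and Gamburd \cite{bg} then gives our criterion.

\begin{proposition}\label{criterion}
Given $\kappa>0$, there exists $\epsilon>0$ such that, for every $Q$, the following holds for all moduli $q\geq Q''(\kappa,Q)$.\\
If $t$ generates $G_q$ and $\kappa$-expands small sets modulo every divisor of $q$ that is at least $Q$, then $\|\pi(\mu_t)\|\leq1-\epsilon$ for every primitive representation $\pi$ of $G_q$.
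\end{proposition}
\begin{proof}
Let $H$ be a subgroup of $G_q$, and let $q_1$ be the product of the primes at which its projection is proper. By (A), $H$ projects onto $G_{q/q_1}$, so $[G_q:H]\leq q_1^d$. Apply Proposition~\ref{subgroups} modulo $q_1$. For $n\geq\log q$ we get
\begin{equation}\label{nonconc}
\mu_t^{*n}(gH)\leq Q'^{\kappa'}[G_q:H]^{-\kappa'/d},
\end{equation}
the bound being trivial when $q_1<Q'$.

Let $\nu=\mu_t^{*n}$ with $n\geq\log q$, and suppose that $\|\nu\|_2^2\geq|G_q|^{-1+1/(4d)}$. We claim that $\|\nu*\nu\|_2\leq q^{-\beta}\|\nu\|_2$ for some $\beta=\beta(\kappa)>0$, provided $q$ is large. If not, let $A$ be given by Lemma~\ref{bsg} with $K=q^\beta$. By (\ref{nonconc}),
$$\frac{|A\cap gH|}{|A|}\leq q^{O(\beta)}[G_q:H]^{-\kappa'/d}$$
for all $g$ and $H$. In particular $|A|\geq q^{-O(\beta)}|G_q|^{\kappa'/d}$. We also have $|A|\leq q^{O(\beta)}|G_q|^{1-1/(4d)}$ and $|AAA|\leq q^{O(\beta)}|A|$. For $\beta$ small this contradicts Theorem~\ref{product}.

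After a bounded number of doublings we therefore reach $n\leq C(\kappa)\log q$ with $\|\mu_t^{*n}\|_2^2\leq|G_q|^{-1+1/(4d)}$. By Parseval's formula,
$$\dim\pi\cdot\|\pi(\mu_t)\|^{2n}\leq|G_q|\,\|\mu_t^{*n}\|_2^2\leq q^{1/4}.$$
Since $\dim\pi\geq q^{1/2}$, we get $\|\pi(\mu_t)\|\leq q^{-1/(8n)}$.
\end{proof}

\section{Proof of the expansion theorem}\label{proof}

\subsection{Large primes}

We first deal with primes that are larger than a power of $\log q$. The input is Breuillard's strong Tits alternative, whose use for finite groups goes back to \cite{brg}. For a single prime, the ideas of this subsection are close to those of \cite{brg,bb}.

\begin{theorem}[{\cite[Theorem~1.1]{breuillard}}]\label{tits}
For each $N$ there exists $M$ such that the following holds for every field $K$. If $S\subset GL_N(K)$ is finite, symmetric and contains $1$, then either $S$ generates a virtually solvable group, or $S^M$ contains two free generators of a free group.
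\end{theorem}

Let $\mu$ be the measure attached to a basis of the free group $F_k$. Call an irreducible subvariety $Y$ of $G^k$ over $\Fb_p$ \emph{rigid} if all the functions $z\mapsto\Tr\Ad w(z)$, $w\in F_k$, are constant on $Y$. Call it \emph{mobile} otherwise.

\begin{lemma}\label{mobile}
There exists $c_0>0$ such that the following holds for every irreducible $Y\subset G^k$.
\begin{enumerate}
\item If $Y$ is rigid, it contains $O(p^d)$ generating tuples of $G_p$.
\item If $Y$ is mobile and contains a generating tuple of $G_p$, then for all $n$,
$$\mu^{*n}(\{w\,|\,w=1\mbox{ on }Y\})\leq e^{-c_0n}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Two generating tuples on a rigid variety define irreducible representations of $F_k$ on $\g$ with the same character. These are isomorphic, so they have the same kernel. Modulo the centre, the two tuples therefore differ by an automorphism of the simple quotient of $G_p$. The first part now follows from (A).

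For the second, let $K$ be the function field of $Y$ and let $\Gamma<G(K)$ be generated by the generic point. By Burnside's theorem, there are $d^2$ words whose adjoint matrices span $\End\g$ at the generating tuple. They also span at the generic point, so $\Gamma$ is absolutely irreducible on the Lie algebra. If $\Gamma$ were finite, all traces would lie in $\Fb_p$ and $Y$ would be rigid. So the Zariski closure of $\Gamma$ has a non-zero Lie algebra, which is $\Gamma$-invariant. Hence $\Gamma$ is Zariski dense, and in particular not virtually solvable.

By Theorem~\ref{tits}, two words of bounded length freely generate a free subgroup of $\Gamma$. Since that subgroup is not amenable, $\ell^2(\Gamma)$ has no $c$-invariant unit vector. By (\ref{dirichlet}), $\mu$ acts on $\ell^2(\Gamma)$ with norm at most $e^{-c_0}$.
\end{proof}

\begin{proposition}\label{large}
Let $t_p\in G_p^k$ be independent random tuples, such that each generating tuple of $G_p$ is taken with probability $O(p^{-d-2})$. There exist constants $\kappa>0$ and $D\geq1$ such that, almost surely, the following holds for all but finitely many moduli $q$.\\
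If $t$ generates $G_q$ and all prime factors of $q$ are at least $(\log q)^D$, then $t$ $\kappa$-expands small sets modulo $q$.
\end{proposition}
\begin{proof}
Let $j=kd+1$ and $n=\lfloor\alpha\log q\rfloor$, where $\alpha\in(0,1)$ is so small that $(2k+1)^{jn}\leq q^{1/4}$. For a list $\mathbf{w}$ of words of length at most $n$, let $Z_p(\mathbf{w})$ be the subvariety of $G^k$ over $\Fb_p$ on which they are all equal to $1$. By (C), it has at most $n^C$ components.

Let $E_p(\mathbf{w})$ be the set of generating tuples of $G_p$ that lie on a rigid component of $Z_p(\mathbf{w})$. By Lemma~\ref{mobile}, $t_p\in E_p(\mathbf{w})$ has probability at most $n^Cp^{-2}$. If $D$ is large and $p\geq(\log q)^D$, this is at most $p^{-7/4}$. By independence, the probability that some list of $j$ words satisfies
\begin{equation}\label{trapped}
t_p\in E_p(\mathbf{w})\quad\mbox{for all }p|q
\end{equation}
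is at most $q^{1/4}q^{-7/4}$. This is summable in $q$. So, almost surely, no such list exists when $q$ is large.

Let $\Omega$ be the set of words of length at most $n$ with $w(t)=1$ in $G_q$. We claim that $\mu^{*n}(\Omega)\leq e^{-c_0n/2}$. If not, we construct $w_1,\dots,w_j$ in $\Omega$ such that, for all $i$ and all $p|q$, every mobile component of $Z_p(w_1,\dots,w_i)$ through $t_p$ has dimension at most $kd-i$.

Assume that $w_1,\dots,w_i$ have been chosen. Consider the words that are identically $1$ on a mobile component of $Z_p(w_1,\dots,w_i)$ through $t_p$, for at least one $p|q$. By Lemma~\ref{mobile}, their measure is at most $\omega(q)n^Ce^{-c_0n}$, which is less than $\mu^{*n}(\Omega)$ for $q$ large. So we may choose $w_{i+1}\in\Omega$ outside this set. A mobile component of $Z_p(w_1,\dots,w_{i+1})$ through $t_p$ lies in a component of $Z_p(w_1,\dots,w_i)$, which is also mobile, and the inclusion is strict. This completes the construction. For $i=j$ no mobile component passes through $t_p$, so (\ref{trapped}) holds. This contradiction proves the claim.

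Finally, let $f\in\ell^2(G_q)$ be a $\kappa$-invariant unit vector with support $F$, and let $T_F$ be the compression of $T$ to $\ell^2(F)$. By (\ref{dirichlet}),
$$(1-\kappa^2)^n\leq\Tr T_F^n\leq|F|\,\mu^{*n}(\Omega)\leq|F|e^{-c_0n/2}.$$
For $\kappa$ small and $q$ large, this forces $|F|>q^\kappa$.
\end{proof}

\subsection{From large primes to small primes}

Let $s$ be as in Theorem~\ref{maini}. Write $a_p$ and $y_p$ for the first two entries of $s_p$, and put
$$x_p=(a_p,\ y_pa_py_p^{-1}).$$
This pair does not change when $y_p$ is multiplied on the right by an element that commutes with $a_p$. This is the bending, or twist, deformation familiar from surface groups \cite{goldman}. We call $p$ \emph{ordinary} if $a_p$ is regular semisimple and $x_p$ generates $G_p$.

\begin{lemma}\label{ordinary}
For $p_0$ large enough, at least half of the $k$-tuples in $G_p$ generate. The probability that $p$ is not ordinary is $O(1/p)$. Both $s$ and $x$ satisfy the hypothesis of Proposition~\ref{large}.
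\end{lemma}
\begin{proof}
Over $\mathbb{C}$, choose $a$ generating a Zariski dense subgroup of a maximal torus. This torus lies in finitely many proper closed connected subgroups, and none of them contains a generic conjugate of $a$. So, for generic $y$, the elements $a$ and $yay^{-1}$ generate a Zariski dense subgroup, and some $d^2$ words in them span the endomorphisms of the Lie algebra.

Consequently there is a non-zero function on $G\times G$, defined over $\Z$, whose non-vanishing at $(a,y)$ guarantees three things: $a$ is regular semisimple, these $d^2$ words span, and $a^{C_0!}\neq1$. It remains non-zero modulo every large prime. By (C), it vanishes at a proportion $O(1/p)$ of the pairs in $G_p$. By (B), for every other pair, $a$ and $yay^{-1}$ generate $G_p$. This gives the first two assertions.

Each value of $s_p$ has probability at most $2|G_p|^{-k}$, and $kd\geq d+2$. The centralizer of a non-central element has codimension at least $2$ and bounded degree, so it has $O(p^{d-2})$ points in $G_p$. Hence $x_p$ takes each generating value with probability $O(p^{d-2}|G_p|^{-2})=O(p^{-d-2})$.
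\end{proof}

If $p$ is ordinary, the centralizer $S_p$ of $a_p$ is a maximal torus, and the coset $Y_p=y_pS_p$ is determined by $x_p$. Every tuple with this value of $x_p$ generates $G_p$. So, conditionally on $x$, the elements $y_p$ at the ordinary primes are independent and uniformly distributed in $Y_p(\F_p)$.

Fix $D$ so that Proposition~\ref{large} holds for both $s$ and $x$. Call a modulus $q$ \emph{smooth, of level $L=\lceil\log q\rceil$}, if all its prime factors are ordinary and lie in $[L^{1/2},L^{D+1}]$. For such a modulus,
\begin{equation}\label{omega}
\omega(q)\geq\frac{L-1}{(D+1)\log L}.
\end{equation}
We put
$$\eta=\frac1{2D},\qquad\theta=\frac\eta{8(D+1)},\qquad\ell=\lfloor L^\eta\rfloor,\qquad m=\lfloor L/\ell\rfloor.$$
Words of length $\ell$ in $x$ are so short that the prime factors of $q$ count as large primes for them. This gives the following escape estimate.

\begin{lemma}\label{block}
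There exists $c_2>0$ such that, almost surely, the following holds for every smooth modulus $q$ of large enough level.\\
For each $p|q$, let $\xi_p\in\g$ be a non-zero vector and $W_p<\g$ a proper subspace. If $u$ has law $\mu_x^{*\ell}$, then the probability that $(\Ad u)\xi_p\in W_p$ for at least $\theta\omega(q)/4$ primes $p|q$ is at most $e^{-c_2\ell}$.
\end{lemma}
\begin{proof}
Let $j=\lfloor\alpha\ell/\log L\rfloor$, with $\alpha>0$ a small constant, and let $q_1$ be a product of $j$ prime factors of $q$. Then $\log q_1\leq(D+1)\alpha\ell\leq L^\eta$, so all prime factors of $q_1$ are at least $L^{1/2}\geq(\log q_1)^D$. Propositions~\ref{large} and \ref{criterion} apply to $x$ modulo every divisor of $q_1$ other than $1$, once $L$ is large. Thus $\gap(x,q_1)\geq c$. If $\alpha$ is small enough, we get, for all $g\in G_{q_1}$,
$$\mu_x^{*\ell}(g)\leq|G_{q_1}|^{-1}+(1-c)^\ell\leq2|G_{q_1}|^{-1}.$$
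By irreducibility and (C), a uniform element of $G_p$ sends $\xi_p$ into $W_p$ with probability $O(1/p)$. So $u$ does so at all primes of $q_1$ with probability at most $2(CL^{-1/2})^j$.

Let $R$ be the number of primes $p|q$ with $(\Ad u)\xi_p\in W_p$, and write $\omega=\omega(q)$. Summing over $q_1$, we see that the mean of $\binom Rj$ is at most $2\binom\omega j(CL^{-1/2})^j$. By (\ref{omega}), $\theta\omega/4\geq2j$ for $L$ large. So $R\geq\theta\omega/4$ implies $\binom Rj\geq(\theta/8)^j\binom\omega j$. The probability of this event is therefore at most $2(8C\theta^{-1}L^{-1/2})^j\leq L^{-j/4}$.
\end{proof}

We now define the walk with a rare generator. In the free group on three letters $A$, $B$, $Z$, let
$$\sigma=\mu_{(A,B)}^{*\ell}*\delta_Z*\mu_{(A,B)}^{*\ell},\qquad\nu=(\check\sigma*\sigma)^{*m},$$
where $\check\sigma$ is the image of $\sigma$ under inversion. A word $w$ with law $\nu$ has length $O(L)$, but it contains only $2m\leq4L^{1-\eta}$ letters $Z^{\pm1}$. We write $w(x_p,z)$ for its value at $(A,B)=x_p$ and $Z=z$. An ordinary prime $p$ is called \emph{flat} for $w$ if $w(x_p,z)=1$ for all $z\in Y_p(\Fb_p)$. This depends only on $w$ and $x_p$.

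\begin{lemma}\label{flat}
There exists $c>0$ such that, almost surely, for every smooth modulus $q$ of large enough level $L$,
$$\nu(\{w\,|\,\mbox{more than }\theta\omega(q)\mbox{ primes }p|q\mbox{ are flat for }w\})\leq e^{-cL}.$$
\end{lemma}
\begin{proof}
For each $p|q$, choose $z_p\in Y_p(\F_p)$ and a coroot $\lambda_p$ of $S_p$ over $\Fb_p$. Substitute $z=z_p\lambda_p(\tau)$, where $\tau$ is an indeterminate. The weights of $\lambda_p$ on $\g$ have maximum $h>0$ and minimum $-h$. Let the letters of $w$ act one after the other, from right to left, on a non-zero constant vector of $\g[\tau,\tau^{-1}]$, and follow the degree of this vector in $\tau$.

The letters $A$ and $B$ do not change the degree. A letter $Z^{\pm1}$ lowers it by at most $h$. It raises it by exactly $h$ unless the leading coefficient lies in a certain proper subspace of $\g$. For $Z$, this subspace is the sum of the weight spaces of weight less than $h$. For $Z^{-1}$, it is the image under $\Ad z_p$ of the sum of those of weight greater than $-h$. We say that the letter \emph{fails} at $p$ when the leading coefficient lies in this subspace. If $p$ is flat for $w$, the final degree is $0$, so at least $m$ of the $2m$ letters $Z^{\pm1}$ fail at $p$.

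Suppose that more than $\theta\omega$ primes are flat, where $\omega=\omega(q)$. Then there are more than $\theta m\omega$ failures in all. So at least $\theta m/2$ letters fail at $\theta\omega/4$ primes or more.

On the other hand, each letter $Z^{\pm1}$ is applied just after a block with law $\mu_{(A,B)}^{*\ell}$, independent of everything applied earlier. By Lemma~\ref{block}, conditionally on what precedes this block, the letter fails at $\theta\omega/4$ primes or more with probability at most $e^{-c_2\ell}$. Summing over the possible sets of letters, we bound the probability in the statement by $4^me^{-c_2\ell\theta m/2}$. Since $\ell m\geq L/2$ and $m=o(L)$, this proves the lemma.
\end{proof}

At a prime that is not flat, the small degree in $Z$ makes the word unlikely to vanish.

\begin{lemma}\label{return}
There exists $c_3>0$ such that, almost surely, for every smooth modulus $q$ of large enough level $L$,
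$$\nu(\{w\,|\,w(x,y)=1\mbox{ in }G_q\})\leq e^{-c_3L}.$$
\end{lemma}
\begin{proof}
Let $N_q$ be the $\nu$-measure of the words that satisfy $w(x,y)=1$ in $G_q$ and have at most $\theta\omega(q)$ flat primes dividing $q$. By Lemma~\ref{flat}, it suffices to bound $N_q$. We condition on $x$.

The coset $Y_p$ is irreducible and has bounded degree. If $e$ is its dimension, it has at least $(p-1)^e$ points over $\F_p$. The entries of $w(x_p,z)$ are polynomials of degree $O(m)$ in $z$. So, by (C), if $p$ is not flat for $w$, then $w(x_p,y_p)=1$ with probability at most $Cm/p$. With $\omega=\omega(q)$ and $j=\lceil(1-\theta)\omega\rceil$, independence gives
$$\mathbb{E}[N_q\,|\,x]\leq\sum_{R}\prod_{p\in R}\frac{Cm}p,$$
where $R$ runs over the sets of $j$ prime factors of $q$.

We sum this over the smooth moduli of level $L$ with $\omega$ prime factors. The primes outside $R$ can be chosen in at most $L^{(D+1)\theta\omega}=L^{\eta\omega/8}$ ways. Also, $j\geq\omega/2\geq cL/\log L$ by (\ref{omega}). So, for $L$ large, the sum is at most
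$$L^{\eta\omega/8}\,\frac1{j!}\Big(\sum_{p\leq L^{D+1}}\frac{Cm}p\Big)^j\leq L^{\eta\omega/8}\Big(\frac{Cm(\log L)^2}{L}\Big)^j\leq L^{\eta\omega/8-\eta j/2}\leq L^{-\eta\omega/8}.$$
By (\ref{omega}) again, the sum of $N_q$ over all smooth moduli of level $L$ has expectation at most $e^{-cL}$. Markov's inequality and the Borel--Cantelli lemma show that, almost surely, this sum is at most $e^{-cL/2}$ for all large $L$.
\end{proof}

It remains to return from $\nu$ to the original generators.

\begin{proposition}\label{smooth}
There exists $\kappa>0$ such that, almost surely, $s$ $\kappa$-expands small sets modulo all but finitely many smooth moduli.
\end{proposition}
\begin{proof}
Let $q$ be smooth of large level $L$. Let $f\in\ell^2(G_q)$ be a unit vector that is $\kappa$-invariant for $s$, with support $F$ of cardinality at most $q^\kappa$. Denote by $P$ and $U$ the compressions to $\ell^2(F)$ of convolution by $\mu_x$ and translation by $y$. Then $0\leq P\leq1$, and $\langle(1-P)f,f\rangle\leq2\kappa^2$ by (\ref{dirichlet}).

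Let $f_0$ be the spectral projection of $f$ for $P$ on the interval $[1-\kappa,1]$. We have $\|f-f_0\|^2\leq2\kappa$, so $|\langle Uf_0,f_0\rangle|\geq1/2$ if $\kappa$ is small. Moreover $f_0=P^\ell f_1$ with $\|f_1\|\leq(1-\kappa)^{-\ell}$. The operator $M=P^\ell UP^\ell$ satisfies $\langle Mf_1,f_1\rangle=\langle Uf_0,f_0\rangle$, and so
$$\|M\|\geq\tfrac12(1-\kappa)^{2\ell}.$$
The matrix entries of $M$ are non-negative, and are bounded by those of convolution by the image of $\sigma$ in $G_q$. By Lemma~\ref{return},
$$4^{-m}(1-\kappa)^{4\ell m}\leq\Tr\,(M^*M)^m\leq|F|e^{-c_3L}\leq e^{(\kappa-c_3)L}.$$
As $\ell m\leq L$ and $m=o(L)$, this is impossible for $\kappa$ small and $L$ large.
\end{proof}

\subsection{All square-free moduli}

We can now prove the Expansion Theorem, in a form with a deterministic constant.

\begin{theorem}\label{main}
Let $s$ be as in Theorem~\ref{maini}. There exists $\epsilon=\epsilon(G,k)>0$ such that, almost surely, for all but finitely many moduli $q$, every primitive representation $\pi$ of $G_q$ satisfies
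$$\|\pi(\mu_s)\|\leq1-\epsilon.$$
In particular, $\inf_q\gap(s,q)>0$ almost surely.
\end{theorem}
\begin{proof}
By Lemma~\ref{ordinary}, the sum of $p^{-\eta}\log p$ over the primes that are not ordinary has finite expectation, so it is almost surely finite. Hence, writing $\Lambda=\log q$, the non-ordinary primes below $\Lambda^D$ have product at most $\exp(C\Lambda^{1/2})$, for a random constant $C$. The primes below $(2\Lambda)^{1/2}$ have product $\exp(O(\Lambda^{1/2}))$.

So every large modulus $q$ has a divisor $q_1\geq q^{1/3}$ of one of two kinds. Either all prime factors of $q_1$ are at least $\Lambda^D$, or they are all ordinary and lie in $[(2\Lambda)^{1/2},\Lambda^D]$. In the first case Proposition~\ref{large} applies to $q_1$. In the second case $q_1$ is smooth, and Proposition~\ref{smooth} applies. Either way, $s$ $\kappa$-expands small sets modulo $q_1$, for a deterministic $\kappa>0$. By pushing forward, it $\frac\kappa3$-expands small sets modulo $q$.

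This holds for all large moduli, so Proposition~\ref{criterion} gives the first assertion. Every non-trivial irreducible representation of $G_q$ comes from a primitive representation modulo a divisor of $q$. Only finitely many of these escape the first assertion. For each of them $\|\pi(\mu_s)\|<1$, because $s$ generates and $\pi(\mu_s)$ is a non-negative operator.
\end{proof}

We end with the two consequences announced in the introduction.

\begin{corollary}
Given $\gamma>0$, there exists $\epsilon'>0$ such that, for every modulus $q$, a proportion at least $1-\gamma$ of the generating $k$-tuples $t$ of $G_q$ satisfy $\gap(t,q)\geq\epsilon'$. With the constant $\epsilon$ of Theorem~\ref{main} in place of $\epsilon'$, the proportion tends to $1$ as the least prime factor of $q$ tends to infinity.
\end{corollary}
\begin{proof}
By (A), the image of $s$ in $G_q^k$ is uniformly distributed among the generating tuples. The first assertion holds because $\inf_q\gap(s,q)$ is an almost surely positive random variable. The second holds because the largest exceptional modulus in Theorem~\ref{main} is almost surely finite.
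\end{proof}

\begin{corollary}
Let $t$ be a Haar-random $k$-tuple in $\prod_{p\geq p_0}G_p$, with $k\geq2$. Almost surely, $\gap(t,q)$ is bounded away from zero over all moduli $q$ such that $t$ generates $G_q$.\\
If $k\geq3$ or $G\neq SL_2$, then almost surely there exists $P$ such that $t$ generates a dense subgroup of $\prod_{p\geq P}G_p$, whose action has a spectral gap.
\end{corollary}
\begin{proof}
Replace each non-generating $t_p$ by an independent uniform generating tuple. The resulting sequence has the law of $s$, which gives the first assertion.

For the second, it suffices to check that $t_p$ fails to generate with probability $O(p^{-2})$. For $SL_2$, Dickson's list of subgroups gives the bound $O(p^{1-k})$. In higher rank, proper subgroups have index at least $cp^2$. By \cite{lish}, the probability that a pair fails to generate is at most a constant divided by the least such index.
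\end{proof}

\begin{remark}
The exception in the last corollary is necessary. A random pair in $SL_2(\F_p)$ lies in a Borel subgroup with probability of order $1/p$, so almost surely this happens for infinitely many $p$.
\end{remark}

\begin{remark}
Our argument does not settle the corresponding problems for $G(\Z_p)$ or for $SU(2)$. In Lemma~\ref{return}, a polynomial of degree $m$ loses only a factor $m$ at each prime. Over a local field it can have a zero of order $m$, and the loss then occurs in the exponent.
\end{remark}

\end{document}
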